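\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Prob}{Problem}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\theoremstyle{definition}
\newtheorem{Ass}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hc}{H_{\mathrm{Cont}}}
\newcommand{\Hl}{H_{\mathrm{Latt}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
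\title[Singular spectrum and periodicity in one direction]{Singular spectrum for Schr\"odinger operators which are periodic in one direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Schr\"odinger operators $-\Delta+V$ on the plane whose potential is bounded and periodic in the vertical direction. The spectrum is known to be purely absolutely continuous if, in the horizontal direction, $V$ is constant, periodic or very rapidly decaying. We show that vertical periodicity alone does not suffice. On an interval of quasimomenta, every smooth function of moderate slope is a band function for some smooth and arbitrarily small $V$. In particular, such an operator can have an eigenvalue of infinite multiplicity, and it can have singular continuous spectrum. We also give an explicit Anderson-type model on $\Z^2$, of vertical period four, with a flat band.
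\end{abstract}

\section{Introduction and Main results}

In this paper we ask whether a translation symmetry in a single direction forces the spectrum of a Schr\"odinger operator to be absolutely continuous. The answer is negative. Moreover, the symmetry puts essentially no local restriction on the band functions, although these are analytic for a fully periodic potential.

Our starting point is the work of Matos, Mavi and Schenker \cite{MMS} on highly correlated disorder. In their ``vertical'' model one sample of the Anderson model is repeated on every horizontal half-line, and the half-lines are joined along their ends. They prove that the spectrum is purely absolutely continuous and that vertical transport is ballistic. They also point out that their proof of absolute continuity does not use the nature of the horizontal operator. This suggests a general principle: a potential which repeats itself vertically should produce absolutely continuous spectrum, whatever it does horizontally. The same question is familiar in the theory of periodic operators, where it arises for waveguides and surfaces. There the principle has been confirmed under strong assumptions on the horizontal behavior, reviewed in \S\ref{sec:review}. To our knowledge it was not known whether a bounded potential, periodic in one direction, can produce any singular spectrum at all.

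\subsection{Overview of the models}
The operators of interest are
$$\Hc=-\Delta+V\ \text{ on } L^2(\R^2)\qquad\text{and}\qquad \Hl=-A_{\Z^2}+V\ \text{ on } \ell^2(\Z^2),$$
where $A_{\Z^2}$ is the adjacency operator. Points of the plane are written $(x,y)$.

\begin{Ass}\label{ass:1}
The potential $V$ is real, bounded and periodic in $y$. For $\Hc$ the period is $2\pi$.
\end{Ass}

By Floquet theory \cite[\S XIII.16]{RS}, $\Hc$ is unitarily equivalent to the direct integral over $k\in[0,1)$ of the operators
\begin{equation}\label{eq:fiber}
h(k)=-\partial_x^2+(-i\partial_y+k)^2+V\quad\text{on } L^2\big(\R\times(\R/2\pi\Z)\big).
\end{equation}
We call $E$ a \emph{band function} on an interval $I$ if $E(k)$ is an eigenvalue of $h(k)$ for every $k\in I$.

\subsection{Prescribed band functions for $\Hc$}
Our main result is the following.

\begin{thm}\label{thm:main}
For every $\epsilon>0$ and $p\ge0$ there is $\delta>0$ with the following property. Let $I=[\frac12+\delta,\frac12+2\delta]$ and let $E:\R\to\R$ be any $C^\infty$ function such that
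\begin{equation}\label{eq:slope}
E(\tfrac12)=\tfrac54\qquad\text{and}\qquad |E'|\le\tfrac12 .
\end{equation}
Then there is a real potential $V(x,y)=W(x)+U(x)\cos y$, smooth with bounded derivatives of all orders and with $\sup|V|\le\epsilon$, for which $E$ is a band function on $I$. The eigenfunctions $u_k$ may be chosen to depend continuously on $k$ in $L^2$, and to satisfy $\sup_{k\in I}\|\,|x|^pu_k\|_{L^2}<\infty$.
\end{thm}

The proof, given in \S\ref{sec:cont}, has the following outline.
\begin{enumerate}
\item Near $(k,E)=(\frac12,\frac54)$ exactly two Fourier modes in $y$ propagate horizontally. One of them drifts upwards and the other downwards. The remaining modes are evanescent.
\item A potential depending only on $x$ acts as a mirror for each mode. By inverse scattering, the phase of the reflection can be prescribed as a function of $k$. The only constraint is causality, which fixes the sign of the derivative of this phase. It prevents a mirror from damping a freely propagated wave on a whole interval of $k$.
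\item A weak slab proportional to $\cos y$ exchanges the two modes. Since they drift in opposite directions, the exchange reverses the sign in question. A mirror placed behind the slab can then reduce the solution by a large factor $\lambda$ for all $k\in I$ at once.
\item One such step increases the length of the system by only a small power of $\lambda$. Iterating it gives a square integrable solution.
\end{enumerate}

\subsection{Singular spectrum for $\Hc$}
Choosing a function $E$ with a large critical set, we obtain both kinds of singular spectrum.

\begin{cor}\label{cor:singular}
For every $\epsilon>0$ there is a smooth potential satisfying Assumption \ref{ass:1}, with $\sup|V|\le\epsilon$, such that $\Hc$ has an eigenvalue of infinite multiplicity and non-empty singular continuous spectrum. The same holds in $L^2(\R^d)$, with a potential periodic in $n$ coordinate directions, whenever $1\le n\le d/2$.
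\end{cor}

\subsection{A flat band for $\Hl$}
On the lattice there is an explicit example, which tolerates disorder. In \S\ref{sec:def} we define a set $\Omega\subset\Z\times\{0,1\}$. Given $M>0$ and $\omega:\Z\times\{0,1\}\to\R$, we put
\begin{equation}\label{eq:Vlatt}
V=M\mathbf 1_{\Omega^c}+\omega\ \text{ on }\Z\times\{0,1\},\qquad V(x,y+2)=-V(x,y).
\end{equation}

\begin{thm}\label{thm:latt}
There are $M_0<\infty$ and $\omega_0>0$ such that, if $M\ge M_0$ and $\sup|\omega|\le\omega_0$, then $0$ is an eigenvalue of infinite multiplicity of $\Hl$.
\end{thm}

In particular, $\omega$ may consist of independent random variables. One then has a highly correlated Anderson-type model, of vertical period four, with states that do not move at all. For $\omega=0$ the potential is an interface between two doubly periodic ones.

\begin{Rem}
For any Schr\"odinger operator $h$ on $\ell^2(\Z)$, the operator $\Hl\otimes1+1\otimes h$ contains a copy of $h$. Taking the Fibonacci Hamiltonian \cite{Suto} gives singular continuous spectrum on $\Z^3$ with a potential periodic in one direction.
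\end{Rem}

\subsection{Organization of the paper}
Earlier results are reviewed in \S\ref{sec:review}, and the models are described in detail in \S\ref{sec:def}. In \S\ref{sec:persp} we discuss the origin of the ideas and some open problems. Theorem \ref{thm:main} and Corollary \ref{cor:singular} are proved in \S\ref{sec:cont}, and Theorem \ref{thm:latt} in \S\ref{sec:latt}. Appendix \ref{sec:holder} contains the estimates in H\"older spaces used in \S\ref{sec:cont}.

\section{A short review of partially periodic operators}\label{sec:review}

If $V$ does not depend on $y$, then the spectral measures of product states are convolutions with an absolutely continuous measure, so the spectrum is purely absolutely continuous. If $V$ is periodic in all directions, the same conclusion is a theorem of Thomas \cite{Thomas}. In that case the fibers have compact resolvent, so the band functions are analytic, and continuation to complex quasimomenta shows that they are not constant. See \cite{Kuchment} for a survey. Flat bands do occur for magnetic operators, on some periodic graphs, and for divergence form operators with non-Lipschitz coefficients \cite{Filonov}.

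When $V$ is periodic in only some directions, the fibers \eqref{eq:fiber} have essential spectrum, and eigenvalues embedded in it are out of reach of analytic perturbation theory. Filonov and Klopp \cite{FK} proved absolute continuity for potentials which decay super-exponentially in the remaining directions. Hoang and Radosz \cite{HR} excluded eigenvalues for a Helmholtz operator describing a line defect in a two dimensional periodic medium. More recently, ballistic transport along the periodic directions was established for potentials supported near a line or a subspace \cite{BDMY,BDKMY}. Each of these works assumes a precise form of the medium at horizontal infinity. Theorem \ref{thm:main} shows that some such assumption is necessary, even for small and smooth potentials.

\section{Definition of the Models}\label{sec:def}

We begin with $\Hc$. Let $V=W(x)+U(x)\cos y$ and write $u=\sum_{m\in\Z}u_m(x)e^{imy}$. The equation $h(k)u=Eu$ becomes $\cL u=Vu$, where
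\begin{equation}\label{eq:channels}
(\cL u)_m=u_m''+\big(E-(k+m)^2\big)u_m,\qquad (Vu)_m=Wu_m+\tfrac12U(u_{m+1}+u_{m-1}).
\end{equation}
We regard $u$ as a function of $x$ with values in $\ell^2(\Z)$. The coefficients in \eqref{eq:channels} are real for real $(k,E)$, and a solution is called \emph{real} if all $u_m$ are real.

Near $(k,E)=(\frac12,\frac54)$ the channels $m=-1$ and $m=0$ are \emph{open}. We label them $+$ and $-$, respectively. Their wave numbers are
$$\xi_+=\sqrt{E-(k-1)^2},\qquad \xi_-=\sqrt{E-k^2}.$$
The other channels are \emph{closed}, with decay rates $\gamma_m=\sqrt{(k+m)^2-E}$. Let $P$ project onto the open channels and let $Q=1-P$. The \emph{amplitude} of a solution is the vector $c=(c_+,c_-)$ given by
\begin{equation}\label{eq:amp}
c_\pm(x)=e^{i\xi_\pm x}\big(u_\pm+iu_\pm'/\xi_\pm\big),\qquad\text{so that}\qquad c_\pm'=\frac{i}{\xi_\pm}e^{i\xi_\pm x}(Vu)_\pm .
\end{equation}
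It is constant wherever $V$ vanishes, and $u_\pm=\re(c_\pm e^{-i\xi_\pm x})$ for a real solution. Moving the origin to $x=L$ multiplies $c_\pm$ by $e^{-iL\xi_\pm}$.

Along a curve $E=E(k)$ satisfying \eqref{eq:slope}, we view $\xi_\pm$ as functions of $k$. If $\delta$ is smaller than an absolute constant, then
\begin{equation}\label{eq:opposite}
\xi_\pm(\tfrac12)=1,\qquad \tfrac15<\pm\xi_\pm'(k)<\tfrac45\quad\text{for } \tfrac12\le k\le\tfrac12+3\delta .
\end{equation}
The opposite signs in \eqref{eq:opposite} are what makes the construction possible.

We turn to $\Hl$. The set $\Omega$ in \eqref{eq:Vlatt} is a union of segments of four sites, placed alternately in the two rows:
\begin{equation}\label{eq:Omega}
\Omega=\bigcup_{n\le0}\Gamma_n,\qquad \Gamma_n=\{3n+1,\dots,3n+4\}\times\{n \bmod 2\}.
\end{equation}
Thus $\Gamma_{n-1}$ and $\Gamma_n$ share exactly one column, namely $x=3n+1$.

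\section{Perspectives and Open Problems}\label{sec:persp}

\subsection{On the construction in Theorem \ref{thm:main}}
Adapting a potential to a given solution in order to make that solution decay goes back to von Neumann and Wigner \cite{vNW}. Naboko \cite{Naboko} and Simon \cite{Simon} treated countably many energies in this way, and Kiselev \cite{Kiselev} produced embedded singular continuous spectrum. Here a whole interval of parameters has to be treated with one potential. This is impossible when the parameter is the energy of a single self-adjoint operator, and it becomes possible because of \eqref{eq:opposite}. The exchange of channels imitates the spin echo \cite{Hahn}, and its effect resembles negative refraction \cite{Pendry}. For the mirrors we use the Miura transformation \cite{Miura} and the fact that a Dirac potential is compactly supported when its scattering coefficient $B$ is band-limited. This fact is used for signal design in \cite{Wahls}.

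\subsection{On the flat band of Theorem \ref{thm:latt}}
The eigenvalue comes from a chiral symmetry and a Fredholm index, as do the zero energy edge states of graphene \cite{RH}. A scalar potential on $\Z^2$ destroys the usual sublattice symmetry. In \eqref{eq:Vlatt} it is restored by composing it with half a vertical period.

\subsection{Open Questions}
The potential of Theorem \ref{thm:main} satisfies $\int_{-R}^R\sup_y|V|^2\,dx=O(\log R)$, since each step of the construction contributes a bounded amount. However, it does not tend to zero.

\begin{Prob}
Can $V$ be chosen to tend to zero as $|x|\to\infty$? Which rate of decay excludes singular spectrum?
\end{Prob}

Our mirrors control a function of one variable, so they do not apply directly when $k$ has several components.

\begin{Prob}
Can a bounded potential on $\R^3$ which is periodic in two directions produce singular spectrum?
\end{Prob}

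The mirrors also rely on exact inverse scattering, which has no direct counterpart for lattice potentials.

\begin{Prob}
Can $\Hl$ have singular continuous spectrum under Assumption \ref{ass:1}?
\end{Prob}

\section{Analysis of $\Hc$ -- proofs of Theorem \ref{thm:main} and Corollary \ref{cor:singular}}\label{sec:cont}

All potentials in this section have the form $W(x)+U(x)\cos y$, and their supports refer to the variable $x$.

\subsection{Tempered solutions}
Let $\nu=10^{-3}$. Fix a complex polydisc $\cD$ centered at $(\frac12,\frac54)$ on which $|\xi_\pm-1|\le\nu/2$ and $\re\gamma_m\ge\frac12$ for all closed channels. Let $\cY_\kappa$ be the space of continuous $u:\R\to\ell^2(\Z)$ with
$$|u|_\kappa:=\sup_xe^{-\kappa|x|}\|u(x)\|<\infty .$$

\begin{lem}\label{lem:tempered}
There are absolute constants $\epsilon_0>0$ and $C$ with the following property. Let $(k,E)\in\cD$, $\sup|V|\le\epsilon_0$, $\kappa\in\{\nu,2\nu\}$, $F\in\cY_\kappa$ and $b\in\C^4$. Then $\cL u=Vu+F$ has exactly one solution $u\in\cY_\kappa$ with $(Pu,Pu')(0)=b$, and
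\begin{equation}\label{eq:tempered}
|u|_\kappa+|Pu'|_\kappa\le C\big(|b|+|F|_\kappa\big).
\end{equation}
If $F=0$, then $u$ is analytic in $(k,E)$ and
\begin{equation}\label{eq:tail}
\|Qu(x)\|\le Ce^{-\dist(x,\supp V)/2}\sup_{\supp V}\|u\| .
\end{equation}
\end{lem}

\begin{proof}
Define a right inverse $\cG$ of $\cL$ by
$$(\cG F)_\pm(x)=\int_0^x\frac{\sin\xi_\pm(x-x')}{\xi_\pm}F_\pm(x')\,dx',\qquad
(\cG F)_m(x)=-\int_\R\frac{e^{-\gamma_m|x-x'|}}{2\gamma_m}F_m(x')\,dx'$$
in the open and closed channels, respectively. It is bounded on $\cY_\kappa$, uniformly on $\cD$, and it is analytic in $(k,E)$. No nonzero solution of $\cL u=0$ in a closed channel lies in $\cY_\kappa$. The problem is therefore equivalent to $u=u^0+\cG(Vu+F)$, where $u^0$ is the free solution in the open channels with data $b$. For small $\epsilon_0$ this equation is solved by a Neumann series, and all assertions follow.
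\end{proof}

We write $u^V$ for the solution in $\cY_\nu$ with $F=0$, $Pu(0)=(1,1)$ and $Pu'(0)=0$. By uniqueness it is real for real $(k,E)$, and even in $x$ if $V$ is. For compactly supported $V$, its amplitude to the right of the support is called the \emph{outgoing amplitude}.

\subsection{Exchanging the channels}
Fix a real $\chi\in C_c^\infty(0,1)$ with $\int\chi=2\pi$. For small $\eta>0$ let
$$Z(x,y)=\eta\,\chi(\eta x)\cos y .$$
For real $(k,E)\in\cD$, consider the real solution $z\in\cY_\nu$ of $\cL z=Zz$ whose amplitude is $c$ for $x\le0$. Its amplitude for $x\ge1/\eta$ is $\mathsf T(k,E)c$, where $\mathsf T$ is a real-linear map of $\C^2$, real-analytic in $(k,E)$. Let $\mathsf J(c_+,c_-)=(c_-,c_+)$.

\begin{lem}\label{lem:swap}
As $\eta\to0$ we have $\mathsf T(\frac12,\frac54)=i\mathsf J+O(\eta)$.
\end{lem}

\begin{proof}
Here $\xi_\pm=1$, so $\cG$ has norm $O(1/\kappa)$ on $\cY_\kappa$ for $0<\kappa\le\nu$. The Neumann series thus converges in $\cY_\kappa$ when $\kappa$ is a large fixed multiple of $\eta$. Taking $|c|=1$, we find $\|z\|=O(1)$ on $[0,1/\eta]$, and then $Qz=\cG QZz=O(\eta)$. By \eqref{eq:channels} and \eqref{eq:amp}, the amplitude satisfies
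$$c'=\tfrac i4\,\eta\chi(\eta x)\,\mathsf J\big(c+e^{2ix}\,\overline c\big)+O(\eta^2)\qquad\text{on }[0,1/\eta].$$
Multiply by $\exp\big(-\frac i4\mathsf J\int_0^{\eta x}\chi\big)$ and integrate. Since $c'=O(\eta)$, one integration by parts shows that the term with $e^{2ix}$ contributes $O(\eta)$. Hence $\mathsf T=\exp(\frac{i\pi}2\mathsf J)+O(\eta)$.
\end{proof}

\subsection{Mirrors with prescribed phase}
A potential $W(x)$ does not couple the channels. We take
$$W=q'+q^2,\qquad q\in C_c^\infty(\R)\text{ real}.$$
If $u$ is a real solution of $u''+\xi^2u=Wu$, then $a=u+i(u'-qu)/\xi$ satisfies
\begin{equation}\label{eq:dirac}
a'=-i\xi a+q\,\overline a .
\end{equation}
Outside the support of $q$, the function $e^{i\xi x}a$ is the amplitude \eqref{eq:amp}. Crossing the support changes it according to
$$c\ \longmapsto\ A(\xi)c+B(\xi)\overline c ,$$
where $A$ and $B$ are the scattering coefficients of the Dirac system \eqref{eq:dirac}. Let $\cH f(\xi)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(\xi')}{\xi-\xi'}d\xi'$ be the Hilbert transform. We use the following known result.

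\begin{thm}[Inverse scattering, \cite{FT,KM}]\label{thm:inverse}
Let $g\in C^\infty(\R)$ be real and supported in $[x_0,x_1]$. There is a real $q\in C^\infty(\R)$, supported in $[x_0,x_1]$, whose scattering coefficients are
$$B(\xi)=\int g(x)e^{2i\xi x}dx,\qquad A=\exp(\ell+i\cH\ell),\qquad \ell=\tfrac12\log(1+|B|^2).$$
Moreover, $\|q\|_{H^m}\le F_m\big(\int(1+\xi^2)^m|B|^2d\xi\big)$ for every $m$, where the $F_m$ are universal increasing functions with $F_m(0+)=0$.
\end{thm}

\begin{Rem}
The map $q\mapsto B$ is a bijection of the complex Schwartz space \cite[Part I, Chapters I and II]{FT}, and $q$ is real when $B(-\xi)=\overline{B(\xi)}$. The two Marchenko equations, whose kernels are the Fourier transforms of $B/A$ and $B/\overline A$, show that $q$ vanishes for $x<x_0$ and for $x>x_1$; see also \cite{KM}. The Sobolev bounds follow inductively from the trace identities. The first three of these identify $\frac{4^m}\pi\int\xi^{2m}\log(1+|B|^2)\,d\xi$, for $m=0,1,2$, with $\int q^2$, $\int(q'^2+q^4)$ and $\int(q''^2+10q^2q'^2+2q^6)$.
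\end{Rem}

We measure the oscillation of functions of $k$ or $\xi$ in rescaled H\"older norms. Fix an integer $r\ge1$ and let
\begin{equation}\label{eq:param}
s=6r+\tfrac32,\qquad \lambda=\Lambda^r,\qquad L=\Lambda N .
\end{equation}
For a function $f$ on an interval, $\|f\|_N$ denotes the $C^s$ norm of $f(\cdot/N)$, and $[f]_N$ denotes the $C^{s-1}$ norm of the derivative of $f(\cdot/N)$. The properties (H1)--(H4) of these norms are listed in Appendix \ref{sec:holder}.

From now on, $C$ denotes constants which \emph{depend only on $s$}. The number $\Lambda$ is large depending on $s$. The number $N$ is large depending on $s$, $\Lambda$, $\eta$, $\delta$ and the function $E$.

We need two Fourier multipliers, defined by their action on $f(\xi)=e^{2i\xi x}$:
$$\Pi_Lf=\tau(x/L)f,\qquad S_Nf=\varsigma(x/N)f .$$
Here $\tau\in C_c^\infty(\frac18,5)$ is real and equals $1$ on $[\frac15,\frac92]$, while $\varsigma\in C_c^\infty(-\frac1{20},\frac1{20})$ is real, even and equal to $1$ near $0$. The next lemma is proved in Appendix \ref{sec:holder}.

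\begin{lem}\label{lem:causal}
Let $\phi:\R\to\R$ be smooth, with $\frac14\le\phi'\le4$ and with all derivatives of $\phi'$ bounded. If $N$ is large, depending also on $\phi$, then for all $\mu\in C^s(\R)$
$$\big\|(1-\Pi_L)(\mu e^{2iL\phi})\big\|_L\le C\Lambda^{-s}\|\mu\|_N .$$
\end{lem}

The following is the main step of the construction. Observe that the input $a_\pm$ carries the phase accumulated in the \emph{other} channel.

\begin{prop}\label{prop:mirror}
Let $w_\pm:I\to\C$ satisfy $|\re w_\pm|\le1$ and $[w_\pm]_N\le1$, and put $a_\pm=\exp(w_\pm-iL\xi_\mp)$. There are a real smooth $q$ supported in $[L/8,5L]$ and real functions $\vartheta_\pm$ on $I$, with $[\vartheta_\pm]_L\le C$, such that $A_\pm=A\circ\xi_\pm$ and $B_\pm=B\circ\xi_\pm$ satisfy
\begin{enumerate}[label=(\alph*)]
\item $\|A_\pm\|_L+\|B_\pm\|_L\le C\lambda$;
\item $\big\|\lambda\big(A_\pm a_\pm+B_\pm\overline{a_\pm}\big)-e^{i\vartheta_\pm}\big\|_L\le C/\lambda$;
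\item $\|q\|_{H^m}\le F_m(C_m\lambda^2\delta)$ for every $m$, where $C_m$ depends only on $m$ and $s$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the ideal mirror.} By (H3), we may extend $w_\pm$ to a slightly larger interval $I'\subset(\frac12,\frac12+3\delta)$, with $|\re w_\pm|\le C$ and $[w_\pm]_N\le C$. Let $\chi_0$ be a smooth function with values in $[0,1]$, equal to $1$ on $I$ and supported in the interior of $I'$. By \eqref{eq:opposite}, the four intervals $\pm\xi_+(I')$ and $\pm\xi_-(I')$ are disjoint. For $\sigma\in\{+,-\}$ and $k\in I'$, define at the point $\xi=\xi_\sigma(k)$
$$t=\chi_0(k)\big(\log\lambda+\re w_\sigma(k)\big),\qquad \theta=\im w_\sigma(k),\qquad \phi=-\xi_{-\sigma}(k).$$
Extend $t$ as an even function which vanishes off the four intervals. Extend $\theta$ and $\phi$ to the negative intervals as odd functions. By \eqref{eq:opposite},
\begin{equation}\label{eq:causal}
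\tfrac14<\phi'<4
\end{equation}
on each of the four intervals. By (H1) and (H2) we have $|t|\le\log\lambda+C$ and $[t]_N+[\theta]_N\le C$. Hence
\begin{equation}\label{eq:tbounds}
\|\sinh t\|_N+\|\cosh t\|_N\le C\lambda,\qquad \|(\cosh t)^{-2}\|_N\le C,\qquad \|\log\cosh t\|_N\le C\log\lambda .
\end{equation}
For an odd real function $\alpha$, let
$$A_0=e^{i\alpha}\cosh t,\qquad B_0=\mu e^{2iL\phi},\qquad \mu=-e^{i\alpha+2i\theta}\sinh t .$$
At $\xi=\xi_\pm(k)$ with $k\in I$, we have $e^{2i\theta+2iL\phi}=a_\pm/\overline{a_\pm}$ and $e^t=\lambda|a_\pm|$. Therefore
\begin{equation}\label{eq:ideal}
\lambda\big(A_0a_\pm+B_0\overline{a_\pm}\big)=\lambda e^{-t}e^{i\alpha}a_\pm=e^{i\vartheta_\pm},\qquad \vartheta_\pm:=\alpha\circ\xi_\pm+\im w_\pm-L\xi_\mp .
\end{equation}
It remains to choose $\alpha$ so that $(A_0,B_0)$ is close to the scattering data of a potential supported in $[L/8,5L]$.

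\emph{Step 2: band limitation.} Let $\mathcal K$ be the set of odd real functions $\beta$ on $\R$ with $[\beta]_N\le1$. For $\beta\in\mathcal K$ take
$$\alpha=\cH(\log\cosh t)+\beta,\qquad B=\Pi_LB_0,\qquad \varrho=\tfrac12\log(1+|B|^2)-\log\cosh t .$$
By (H4) and \eqref{eq:tbounds}, $[\alpha]_N\le C\log\lambda$. Since $\Lambda$ is large, it follows that
$$[\alpha]_L\le1,\qquad \|\mu\|_N\le C\lambda(\log\lambda)^{s+1}\le\lambda^2,\qquad \|A_0\|_L+\|B_0\|_L\le C\lambda .$$
The function $B_0$ is a sum of four pieces, one for each interval. By \eqref{eq:causal}, the restriction of $\phi$ to each interval extends to a function as in Lemma \ref{lem:causal}, which does not depend on $w_\pm$ or $N$. That lemma and \eqref{eq:param} give
\begin{equation}\label{eq:Berror}
\|B-B_0\|_L\le C\lambda^2\Lambda^{-s}=C\lambda^{-4}\Lambda^{-3/2}.
\end{equation}
Since $1+|B_0|^2=\cosh^2t$, we have $2\varrho=\log\big(1+(|B|^2-|B_0|^2)/\cosh^2t\big)$. Thus
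\begin{equation}\label{eq:rho}
\|\varrho\|_L\le C\lambda^{-3}\Lambda^{-3/2}.
\end{equation}
Moreover $|\varrho|\le|B-B_0|$, so $\varrho\in L^2$. Finally, $B(-\xi)=\overline{B(\xi)}$, so $\varrho$ is even.

\emph{Step 3: the phase of $A$.} The phase of the coefficient $A$ associated with $B$ is $\cH(\log\cosh t)+\cH\varrho$. Although $\varrho$ is small, $\cH\varrho$ need not be small uniformly in $N$, because of its low frequencies. We therefore choose $\beta$ to match these.

Consider the map $\beta\mapsto S_N\cH\varrho$. By (H4) and \eqref{eq:rho}, it sends $\mathcal K$ into itself. The set $\mathcal K$ is convex, and compact for locally uniform convergence. If $\beta$ converges in this topology, then $B_0$, $B$ and $\varrho$ converge in $L^2$, so $S_N\cH\varrho$ converges uniformly. By the Schauder--Tychonoff theorem there is a fixed point $\beta=S_N\cH\varrho$, which we use from now on.

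We have $B=\int g(x)e^{2i\xi x}dx$ with $g$ real, smooth and supported in $[L/8,5L]$. Let $q$ and $A$ be given by Theorem \ref{thm:inverse}. Then
$$A=A_0\exp\big(\varrho+i(1-S_N)\cH\varrho\big).$$
By (H4) and \eqref{eq:rho}, the exponent has norm $\|\cdot\|_L$ at most $C\Lambda\|\varrho\|_L\le C\lambda^{-3}$. Together with \eqref{eq:Berror}, this gives
$$\|A-A_0\|_L+\|B-B_0\|_L\le C\lambda^{-2}.$$
Since $\|a_\pm\|_L\le C$, parts (a) and (b) follow from \eqref{eq:ideal} and (H2), and so does $[\vartheta_\pm]_L\le C$.

For (c), note that $|B_0|\le C\lambda$ and that $B_0$ is supported in a subset of $[-2,2]$ of measure at most $C\delta$. As $\Pi_L$ is the convolution with a Schwartz kernel at scale $1/L\le1$, we obtain $\int(1+\xi^2)^m|B|^2\le C_m\lambda^2\delta$.
\end{proof}

We also need to control solutions inside the mirror. Let $a$ solve \eqref{eq:dirac} with $a(0)=b$ independent of $\xi$. A direct computation gives $\partial_x\im(\overline a\,\partial_\xi a)=-|a|^2$. Since $a(5L)=e^{-5i\xi L}(Ab+B\overline b)$, part (a) and \eqref{eq:opposite} yield
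\begin{equation}\label{eq:inside}
\int_0^{5L}|a|^2dx\le C\lambda^2L\,|b|^2\qquad\text{for }\xi\in\xi_\pm(I).
\end{equation}

\subsection{Joining the pieces}
Let $V$ be even in $x$ and supported in $|x|\le L/2$. Let $W=q'+q^2$ be supported in $[L/8,5L]$. Suppose that $L\ge16/\eta$ and that $V$, $Z$ and $W$ are bounded by $\epsilon_0$. Put
\begin{equation}\label{eq:sharp}
V^\sharp(x,y)=V(x,y)+Z(|x|-L,y)+W(|x|-L).
\end{equation}
The supports of the pieces are at distance at least $L/16$ from each other. They therefore interact only weakly through the closed channels, as we now verify.

Let $u=u^V$. Let $Z_L$ and $W_L$ be the translates of $Z$ and $W$ by $L$. Let $z\in\cY_\nu$ solve $\cL z=Z_Lz$, with $Pz=Pu$ on $[L/2,L]$. We define an even function $\tilde u$ as follows. Its closed part is
$$Q\tilde u(x)=Qu(x)+Qz(x)+Qz(-x).$$
Its open part equals $Pu$ on $[0,L]$ and $Pz$ on $[L,9L/8]$, and it is continued to the right as a solution of $\cL P\tilde u=W_LP\tilde u$.

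\begin{lem}\label{lem:glue}
For all $(k,E)\in\cD$ and $|x|\le7L$,
$$\|(u^{V^\sharp}-\tilde u)(x)\|+\|P(u^{V^\sharp}-\tilde u)'(x)\|\le Ce^{-L/50}.$$
\end{lem}

\begin{proof}
For $x\ge0$ we have $\cL\tilde u=Vu+Z_Lz+W_LP\tilde u$, and hence
$$F:=\cL\tilde u-V^\sharp\tilde u=V(u-\tilde u)+Z_L(z-\tilde u)-W_LQ\tilde u .$$
On the support of each piece, the factor multiplying it is a sum of closed parts generated by the other pieces. By \eqref{eq:tempered} and its translate, $u$ is bounded by $Ce^{2\nu L}$ on $\supp V$, and so is $z$ on $\supp Z_L$. Thus \eqref{eq:tail} gives $\sup\|F\|\le Ce^{2\nu L-L/32}$. The difference $u^{V^\sharp}-\tilde u$ lies in $\cY_\nu$ and has zero data at the origin. By \eqref{eq:tempered}, the quantity to be estimated is at most $Ce^{9\nu L-L/32}\le Ce^{-L/50}$.
\end{proof}

Let $c$ and $c^\sharp$ be the outgoing amplitudes of $u^V$ and $u^{V^\sharp}$. The amplitudes \eqref{eq:amp} of $u^{V^\sharp}$ and $\tilde u$ at $x=6L$ are analytic on $\cD$. By Lemma \ref{lem:glue} they differ there by $O(e^{-L/100})$. Suppose the curve $(k,E(k))$, $k\in I$, lies in the concentric polydisc of half the size. Then Cauchy's estimates give, along this curve,
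\begin{equation}\label{eq:recursion}
c^\sharp_\pm=e^{iL\xi_\pm}\big(A_\pm b_\pm+B_\pm\overline{b_\pm}\big)+O(e^{-L/100}),\qquad b=\mathsf T\big(e^{-iL\xi_+}c_+,\,e^{-iL\xi_-}c_-\big).
\end{equation}
The error is measured in $C^s(I)$, with a constant depending only on $s$ and the function $E$.

\subsection{The iteration: proof of Theorem \ref{thm:main}}
We may assume $\epsilon\le\epsilon_0$. The parameters are chosen in the following order.
\begin{enumerate}[label=(\roman*)]
\item Fix an integer $r>2p+1$, and then a large $\Lambda$. This determines $s$ and $\lambda$.
\item Using Lemma \ref{lem:swap}, choose $\eta$ so that $\sup|Z|\le\epsilon$ and $\|\mathsf T(\frac12,\frac54)-i\mathsf J\|\le\frac12\lambda^{-3}$.
\item Choose $\delta$ so small that, for every $E$ satisfying \eqref{eq:slope}, the relations \eqref{eq:opposite} and \eqref{eq:recursion} hold and $\|\mathsf T(k,E(k))-i\mathsf J\|\le\lambda^{-3}$ on $I$. We also require that Proposition \ref{prop:mirror}(c), with $m=2$, implies $\sup|q'+q^2|\le\epsilon$.
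\item Given the function $E$, choose a large $N_0$.
\end{enumerate}
Let $C_1\ge7$ be a constant depending only on $s$, specified below. We may assume $\Lambda\ge C_1$. Set
$$L_j=\Lambda N_j,\qquad N_{j+1}=C_1L_j .$$

We construct even potentials $V_j$ bounded by $\epsilon$, with $V_0=0$ and with $V_j$ supported in $|x|\le6L_{j-1}$ for $j\ge1$. They will be such that the outgoing amplitude $c^{(j)}$ of $u^{V_j}$ satisfies, on $I$,
\begin{equation}\label{eq:induction}
c^{(j)}_\pm=\lambda^{-j}\exp w^{(j)}_\pm,\qquad |\re w^{(j)}_\pm|\le1,\qquad [w^{(j)}_\pm]_{N_j}\le1 .
\end{equation}
For $j=0$ this holds with $w^{(0)}_\pm=0$.

Assume \eqref{eq:induction} and write $N=N_j$ and $L=L_j$. Apply Proposition \ref{prop:mirror} with $w_\pm=w^{(j)}_\mp+i\pi/2$. Define $V_{j+1}=V_j^\sharp$ by \eqref{eq:sharp}, using the resulting mirror. By (iii) and (H2) we have $\|\mathsf T-i\mathsf J\|_L\le C\lambda^{-3}$. The vector $b$ in \eqref{eq:recursion} therefore satisfies
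$$\|\lambda^jb_\pm-a_\pm\|_L\le C\lambda^{-3}.$$
We insert this in \eqref{eq:recursion} and use Proposition \ref{prop:mirror}(a) and (b). Since $\lambda^{j+1}\le L^r$ and $N_0$ is large, the exponentially small error is negligible. We obtain
$$\lambda^{j+1}c^{(j+1)}_\pm=e^{i(\vartheta_\pm+L\xi_\pm)}(1+f_\pm),\qquad \|f_\pm\|_L\le C/\lambda .$$
Hence $w^{(j+1)}_\pm=i(\vartheta_\pm+L\xi_\pm)+\log(1+f_\pm)$ has real part bounded by $1$, and $[w^{(j+1)}_\pm]_L\le C$. We take $C_1$ at least as large as this last constant. Then $[w^{(j+1)}_\pm]_{N_{j+1}}\le1$ by (H1), which completes the induction.

Let $V=\lim_jV_j$. It is a locally finite sum of pieces with disjoint supports, so it is smooth and $\sup|V|\le\epsilon$. Its derivatives are bounded by Proposition \ref{prop:mirror}(c). For $k\in I$, let $u_k=u^V$ at the point $(k,E(k))$. This is a nonzero solution of \eqref{eq:channels}, and it remains to show that it decays. Below, $C'$ denotes constants independent of $j$ and $k$.

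The difference $u_k-u^{V_{j+1}}$ has zero data at the origin. It solves the equation of Lemma \ref{lem:tempered} with $F=(V-V_{j+1})u^{V_{j+1}}$. This $F$ vanishes for $|x|<L_{j+1}$, so $|F|_{2\nu}\le C'e^{-\nu L_{j+1}}$. Let $\tilde u_j$ be the function of Lemma \ref{lem:glue} used in passing from $V_j$ to $V_{j+1}$. Since $L_{j+1}\ge15L_j$, that lemma and \eqref{eq:tempered} give
\begin{equation}\label{eq:final}
\|u_k(x)-\tilde u_j(x)\|\le C'e^{-\nu L_j}\qquad\text{for }|x|\le7L_j .
\end{equation}

We estimate $\tilde u_j$ on $R_j=[7L_{j-1},7L_j]$, for $j\ge1$. By \eqref{eq:induction}, its open part is $O(\lambda^{-j})$ outside the mirror. Inside the mirror it is controlled by \eqref{eq:inside}, with $|b|\le C'\lambda^{-j}$. By \eqref{eq:tail}, we have $Qz=O(\lambda^{-j})$ everywhere and $Qu^{V_j}=O(e^{-L_{j-1}/4})$ on $R_j$. All exponentially small terms, including the one in \eqref{eq:final}, are $O(\lambda^{-j})$. Hence
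$$\int_{R_j}\|u_k(x)\|^2dx\le C'L_j\lambda^{-2j}.$$
Since $L_j\le L_0\Lambda^{2j}$ and $r>2p+1$,
$$\sum_{j\ge1}\int_{R_j}(1+x)^{2p}\|u_k(x)\|^2dx\le C'\sum_{j\ge1}\Lambda^{2j(2p+1-r)}<\infty ,$$
and the series converges uniformly in $k\in I$. As $u_k$ is even in $x$, it is a square integrable distributional solution of $h(k)u=E(k)u$. It therefore lies in the domain of $h(k)$ and is an eigenfunction. By Lemma \ref{lem:tempered} it depends continuously on $k$ on bounded sets of $x$, and its tails are uniformly small, so it is continuous in $L^2$. This proves Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollary \ref{cor:singular}}
Let $I$ be given by Theorem \ref{thm:main}. Choose in $I$ a closed interval $K_0$ of positive length and a Cantor set $K_1$ of positive measure, disjoint from $K_0$. Let $g:\R\to[0,\frac12]$ be smooth with zero set $K_0\cup K_1$, and apply the theorem to $E(k)=\frac54+\int_{1/2}^kg$.

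The map $f\mapsto f(k)u_k/\|u_k\|$ embeds $L^2(I)$ isometrically in the direct integral. Its range is a reducing subspace, on which $\Hc$ acts as multiplication by $E(k)$. Since $E$ is constant on $K_0$, the space $L^2(K_0)$ consists of eigenfunctions. On $K_1$ the function $E$ is injective, and $|E(K_1)|\le\int_{K_1}|E'|=0$. The spectral measures of vectors in $L^2(K_1)$ are therefore continuous and singular.

For the second assertion, take the sum of $n$ such operators acting in separate pairs of variables. If $d>2n$, add in the remaining variables an operator with a shallow smooth well that has a bound state. Tensoring with eigenfunctions of the other summands shows that the sum contains a translated copy of $\Hc$. \qed

\section{Analysis of $\Hl$ -- proof of Theorem \ref{thm:latt}}\label{sec:latt}

By \eqref{eq:Vlatt}, $\Hl$ anticommutes with the map $\psi\mapsto(-1)^{x+y}\psi(x,y+2)$. For $|\zeta|=1$ we look for solutions of $\Hl\psi=0$ such that
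\begin{equation}\label{eq:chiral}
\psi(x,y+2)=\zeta(-1)^{x+y}\psi(x,y).
\end{equation}
For such $\psi$, the function $\Hl\psi$ satisfies \eqref{eq:chiral} with $-\zeta$ in place of $\zeta$. It therefore suffices to solve the equation on the rows $y=0,1$. With $f=\psi(\cdot,0)$ and $g=\psi(\cdot,1)$, it reads $T(f,g)=0$, where $T$ acts on $\ell^2(\Z\times\{0,1\})$ by
$$T\binom fg(x)=\binom{f(x+1)+f(x-1)+\big(1-\overline\zeta(-1)^x\big)g(x)-V(x,0)f(x)}{g(x+1)+g(x-1)+\big(1+\zeta(-1)^x\big)f(x)-V(x,1)g(x)} .$$

\begin{lem}\label{lem:index}
For $\zeta=1$ and $\omega=0$, the compression $T_0$ of $T$ to $\ell^2(\Omega)$ is surjective and has a one dimensional kernel.
\end{lem}

\begin{proof}
For $\zeta=1$, the first equation contains $2g(x)$ for odd $x$ and does not contain $g$ for even $x$. The second contains $2f(x)$ for even $x$ and does not contain $f$ for odd $x$. Distinct segments \eqref{eq:Omega} in the same row are not adjacent. Thus the only coupling between segments is that the equation at the left end of $\Gamma_n$ contains $2t_{n-1}$, where $t_{n-1}$ is the value at the right end of $\Gamma_{n-1}$.

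Number the sites of $\Gamma_n$ from $1$ to $4$. On this segment, $T_0\psi=h$ becomes
$$\psi_2+2t_{n-1}=h_1,\qquad \psi_1+\psi_3=h_2,\qquad \psi_2+\psi_4=h_3,\qquad \psi_3=h_4 .$$
These equations determine $\psi_1,\psi_2,\psi_3$ in terms of $h$ and the numbers $t_n$. Since $t_n=\psi_4$, what remains is
$$t_{n-1}=\tfrac12(t_n+h_1-h_3),\qquad n\le0 .$$
For $h\in\ell^2(\Omega)$ and any value of $t_0$, this recursion has exactly one solution, and that solution is square summable.
\end{proof}

On $\ell^2(\Omega^c)$, the compression of $T$ is $-M+O(1)$, which is invertible for large $M$. Eliminating these sites identifies the kernel of $T$ with that of a Schur complement on $\ell^2(\Omega)$, of the form
$$T_0+O\big(|\zeta-1|+\sup|\omega|+M^{-1}\big).$$
The conclusion of Lemma \ref{lem:index} is stable under small perturbations in norm, and the kernel varies continuously. Hence, for suitable $M_0$ and $\omega_0$, there is a short arc $\mathcal A$ around $\zeta=1$ and a continuous family $\psi_\zeta$, $\zeta\in\mathcal A$, of solutions of $\Hl\psi_\zeta=0$ which satisfy \eqref{eq:chiral} and are normalized in $\ell^2(\Z\times\{0,1,2,3\})$.

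By \eqref{eq:chiral}, $\psi_\zeta(x,y+4)=\zeta^2\psi_\zeta(x,y)$. Parseval's identity in the variable $\zeta^2$ shows that
$$\varphi\ \longmapsto\ \int_{\mathcal A}\varphi(\zeta)\,\psi_\zeta\,|d\zeta|$$
is a positive multiple of an isometry from $L^2(\mathcal A)$ to $\ell^2(\Z^2)$. Its range lies in the kernel of $\Hl$, which is therefore infinite dimensional. \qed

\appendix
\section{Rescaled H\"older norms: proof of Lemma \ref{lem:causal}}\label{sec:holder}

Recall that $s$ is not an integer, that $L=\Lambda N$, and that $C$ depends only on $s$. After rescaling, the following are standard facts about $C^s$, on intervals of length at least $1/N$.

\begin{enumerate}[label=(H\arabic*)]
\item We have $\|fg\|_N\le C\|f\|_N\|g\|_N$, $\|f\|_L\le\|f\|_N$ and $[f]_L\le(N/L)[f]_N$. If the derivatives of $F$ of order at most $s+1$ are bounded by $K$ on the convex hull of the range of $f$, then $\|F\circ f\|_N\le CK(1+[f]_N)^{s+1}$.

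\item For a fixed smooth function $f$ on a compact interval, $[f]_N\to0$ and $[Nf]_N\to\sup|f'|$ as $N\to\infty$. Consequently, for large $N$, composition with $\xi_\pm$ or their inverses changes $\|\cdot\|_N$ and $[\,\cdot\,]_N$ by a factor of at most $C$.

\item A function on $I$ extends to the $\delta/n$-neighborhood of $I$, where $n=s+\frac12$, in such a way that $[f]_N$ and $\sup|\re f|$ grow by a factor of at most $C$. At the left endpoint $k_0$ one sets $f(k_0-v)=\sum_{i=1}^nc_if(k_0+iv)$, where $\sum_ic_i(-i)^l=1$ for $0\le l<n$. The right endpoint is treated in the same way.

\item For functions on $\R$, assumed square integrable wherever $\cH$ appears,
$$\|(1-S_L)f\|_L\le C\Lambda^{-s}\|f\|_N,\qquad \|(1-S_N)f\|_L\le C\Lambda[f]_L,$$
$$[\cH f]_N\le C\|f\|_N,\qquad [S_N\cH f]_N\le C\sup|f| .$$
\end{enumerate}

The first bound in (H4) is Jackson's estimate. It holds because the kernel of $S_L$ has vanishing moments, so that only the top order H\"older seminorm of $f$ enters. The second follows from the mean value theorem. The third expresses that $\partial\cH$, the multiplier by the modulus of the frequency, maps $C^s$ to $C^{s-1}$. The fourth holds because $\partial^lS_1\cH$ has an integrable kernel for $l\ge1$.

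\begin{proof}[Proof of Lemma \ref{lem:causal}]
Let $\mu_0=S_L\mu$. For large $N$ we have $\|e^{2iL\phi}\|_L\le C$, and $\Pi_L$ is bounded in $\|\cdot\|_L$. By (H4), the difference $\mu-\mu_0$ therefore contributes at most $C\Lambda^{-s}\|\mu\|_N$.

To treat $\mu_0$, write $\Pi_Lf(\xi)=\int\psi(v)f(\xi-v/L)\,dv$, where $\psi$ is the Schwartz function with $\int\psi(v)e^{-2ivx}dv=\tau(x)$. Define $\Theta$ by
$$2L\phi(\xi-v/L)=2L\phi(\xi)-2v\phi'(\xi)+\Theta(v,\xi).$$
Then $\Theta$ and each of its derivatives in $\xi$ are $O(v^2/L)$, with constants depending on $\phi$. The function $\mu_0$ contains only frequencies $e^{2i\xi x}$ with $|x|\le L/20$, and for these $\tau(\phi'(\xi)+x/L)=1$. Hence
$$\int\psi(v)e^{-2iv\phi'(\xi)}\mu_0(\xi-v/L)\,dv=\mu_0(\xi),$$
and consequently
$$(\Pi_L-1)(\mu_0e^{2iL\phi})(\xi)=e^{2iL\phi(\xi)}\int\psi(v)e^{-2iv\phi'(\xi)}\mu_0(\xi-v/L)\big(e^{i\Theta(v,\xi)}-1\big)\,dv .$$
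By (H1) and the rapid decay of $\psi$, the norm $\|\cdot\|_L$ of the right side is at most $C_\phi L^{-1}\|\mu\|_N$. For large $N$ this is smaller than $\Lambda^{-s}\|\mu\|_N$.
\end{proof}

\end{document}
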